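\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,latexsym}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{problem}[lemma]{Problem}
\def\qed{\unskip\nobreak\hfill$\Box$\par\medskip}
\def\proof{\noindent{\bf Proof.}\quad}
\def\bZ{{\mathbb Z}}
\def\eps{\varepsilon}

\begin{document}

\title{Graphs Containing no Sparse 4-Additive Spanners
\footnote{{\it Keywords:} additive spanners, distance preservers,
Behrend's construction, lattice lines.
\hfill\break\indent{\it Mathematics Subject Classification:}
05C12, 05C35, 11B25.}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A subgraph $H$ of a graph $G$ is a {\em $\beta$-additive spanner} if
$d_H(u,v)\le d_G(u,v)+\beta$ for all vertices $u,v$.
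Every graph on $n$ vertices has a $2$-additive spanner with $O(n^{3/2})$
edges and a $6$-additive spanner with $O(n^{4/3})$ edges, and neither
exponent can be lowered. It has been an open problem whether
$n^{4/3+o(1)}$ edges are already enough for $\beta=4$.

We show that they are not. We construct bipartite graphs in which every
$4$-additive, and even every $5$-additive, spanner has at least
$n^{35/26-o(1)}$ edges. The graphs are built from lattice lines whose
slopes have their digits in a set without three-term arithmetic
progressions. The same lines show that preserving the distances among
$\sigma$ given vertices may require $\sigma^{2+\delta}$ edges even when
$\sigma=n^{1-\eps}$.
\end{abstract}

\section{Spanners, emulators, and distance preservers}

We begin with the known bounds on additive spanners and with our main
theorem. Then we turn to two neighbouring questions, on emulators and on
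distance preservers, and describe the method. Section~2
develops the arithmetic and geometric tools. The graphs themselves are
built in Section~3.

\subsection{Spanners with constant additive error}

Graphs are finite, undirected and unweighted unless stated otherwise. The
distance of $u$ and $v$ in $G$ is denoted by $d_G(u,v)$.

\begin{definition}
A spanning subgraph $H$ of $G$ is a {\em $\beta$-additive spanner} of $G$
if $d_H(u,v)\le d_G(u,v)+\beta$ for all $u,v\in V(G)$. Let $s_\beta(n)$ be
the least integer $s$ such that every $n$-vertex graph has a
$\beta$-additive spanner with at most $s$ edges.
\end{definition}

Aingworth, Chekuri, Indyk and Motwani~\cite{ACIM} and Elkin and
Peleg~\cite{EP} proved $s_2(n)=O(n^{3/2})$. Baswana, Kavitha, Mehlhorn and
Pettie~\cite{BKMP} proved $s_6(n)=O(n^{4/3})$. A graph of girth at least
$\beta+3$ has no $\beta$-additive spanner other than itself. Hence
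projective planes give $s_3(n)=\Omega(n^{3/2})$, and generalized
quadrangles~\cite{Ben} give $s_5(n)=\Omega(n^{4/3})$.
Woodruff~\cite{W} obtained the same bounds without using girth. Finally,
Abboud and Bodwin~\cite{AB} showed that $s_\beta(n)\ge n^{4/3-o(1)}$ for
every fixed $\beta$.

These results determine the exponent of $s_\beta(n)$ for every $\beta$
except $4$ and $5$. Together with the theorem of Chechik~\cite{Ch} they give
\begin{equation}\label{eq:old}
 \Omega(n^{4/3})\le s_5(n)\le s_4(n)\le n^{7/5}(\log n)^{O(1)}.
\end{equation}
Whether the lower bound gives the right exponent is a well-known question;
see the survey~\cite{Sur} for background.

\begin{problem}\label{pr:main}
Does every $n$-vertex graph have a $4$-additive spanner with
$n^{4/3+o(1)}$ edges?
\end{problem}

The answer is negative.

\begin{theorem}\label{th:main}
There is a constant $C$ such that for every sufficiently large $n$ there is
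a bipartite graph on $n$ vertices in which every $5$-additive spanner has
at least $n^{35/26}e^{-C\sqrt{\log n}}$ edges. In particular,
$$
 s_4(n)\ge s_5(n)\ge n^{\frac43+\frac1{78}-o(1)}.
$$
\end{theorem}

We know of no earlier improvement on the exponent of the lower bound in
(\ref{eq:old}). The proof is completed in Section~\ref{ss:main}. It settles
Problem~\ref{pr:main}, but it does not determine the exponent of $s_4(n)$.

\subsection{Spanners versus emulators}

A {\em $\beta$-additive emulator} of $G$ is a weighted graph $H$ on $V(G)$,
not necessarily a subgraph, with
$d_G(u,v)\le d_H(u,v)\le d_G(u,v)+\beta$ for all $u,v$.
Dor, Halperin and Zwick~\cite{DHZ} found $4$-additive emulators with
$n^{4/3}(\log n)^{O(1)}$ edges for all graphs. This made a positive answer
to Problem~\ref{pr:main} plausible. Comparing their theorem with ours gives
the following.

\begin{corollary}
There are $n$-vertex graphs whose smallest $4$-additive spanner has at
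least $n^{1/78-o(1)}$ times as many edges as their smallest $4$-additive
emulator.
\end{corollary}

\subsection{Preserving the distances inside a subset}

Let $\Sigma$ be a set of $\sigma$ vertices of $G$. A subgraph $H$ is a
{\em distance preserver} for $\Sigma$ if $d_H(u,v)=d_G(u,v)$ for all
$u,v\in\Sigma$. These subgraphs were introduced by Coppersmith and
Elkin~\cite{CE}. A basic question is how large $\sigma$ must be before a
constant number of edges per pair, $O(\sigma^2)$ in total, is always
enough. This holds trivially when $\sigma=\Omega(n)$. Bodwin~\cite{Bo}
showed that it fails in the range $\sigma\le n^{2/3-o(1)}$. We show that it
fails for every exponent below~$1$.

\begin{theorem}\label{th:subset}
For every $\eps>0$ there are $\delta>0$ and $\sigma_0$ with the following
property. If $\sigma_0\le\sigma\le n^{1-\eps}$, then some $n$-vertex graph
has a set $\Sigma$ of $\sigma$ vertices such that every distance preserver
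for $\Sigma$ has at least $\sigma^{2+\delta}$ edges.
\end{theorem}

The proof, in Section~\ref{ss:subset}, is a simpler version of that of
Theorem~\ref{th:main}.

\subsection{Lines with restricted slopes}

F\"uredi and Ruszink\'o~\cite{FR} obtained hypergraphs without grids and
triangles by taking lattice lines with restricted slopes as edges. Their
proof combines two principles. Slopes from a Behrend-type set exclude
triangles, as in the work of Ruzsa and Szemer\'edi~\cite{RSz}. Small slopes
make the lines obey Euclidean geometry, and a geometric argument then
excludes grids.

Our proof also combines the absence of triangles with geometry.
We apply the two alternately, to the successive digits of the
slope and the position of a line. Suppose that the slopes of two lines have
the same leading digits, so that they differ from a common slope by little.
If a short walk leads from one line to the other, then geometry forces the
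next digits of their positions to agree. The absence of triangles then
forces the next digits of their slopes to agree, and the geometric step can
be repeated on a finer scale. In place of the crossing argument
of~\cite{FR} we use a convexity inequality, and we do not reduce modulo a
prime.

Several ingredients are borrowed. Lines with slopes in convex
position were used as unique shortest paths by Hesse~\cite{He} and by
Coppersmith and Elkin~\cite{CE}. Collecting an error of $2$ in each of three
successive parts of a layered graph, by means of complete bipartite graphs,
is the idea of Woodruff~\cite{W}. Placing many copies of an inner graph into
a Ruzsa--Szemer\'edi graph, and attaching them by subdivided edges, comes
from the obstacle product of Abboud and Bodwin~\cite{AB}; see also
\cite{Bo,BH}. What we add is the alternating argument on digits
(Lemma~\ref{le:unique}) and the funnels of Section~\ref{ss:funnel}.

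\section{Tools from additive number theory and convex geometry}

The $c$th coordinate of a vector $x$ is written $x[c]$, and $|x|$ is the
Euclidean norm. In a {\em layered} graph the vertices are split into
consecutive layers and every edge joins two neighbouring layers. Each step
of a walk is then {\em forward} or {\em backward}. A walk that ends $\ell$
layers after its start and has $j$ backward steps has length $\ell+2j$.

\subsection{Short lines without triangles}

\begin{lemma}\label{le:behrend} {\rm (Behrend~\cite{Be})}\quad
There is a $\gamma>0$ such that for every integer $q\ge2$ some set
$M\subset\{0,\dots,q-1\}$ of size at least $qe^{-\gamma\sqrt{\log q}}$ has
no solution of $\alpha'+\alpha''=2\alpha$ other than
$\alpha'=\alpha''=\alpha$.
\end{lemma}

Think of $(\tau-\alpha,\ \tau,\ \tau+\alpha)$ as a three-point line with
middle point $\tau$ and slope $\alpha\in M$. The next statement says that
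such lines form no triangle.

\begin{lemma}\label{le:triangle}
Let $\alpha,\alpha',\alpha''\in M$ and $\tau,\tau',\tau''\in\bZ$ satisfy
$\tau'-\alpha'=\tau-\alpha$ and $\tau''+\alpha''=\tau+\alpha$. If
$\tau'=\tau''$, then $\alpha=\alpha'=\alpha''$ and $\tau=\tau'=\tau''$.
\end{lemma}

\proof Subtracting the two equations gives $\alpha'+\alpha''=2\alpha$. \qed

\subsection{Walks in a layered lattice}

Let $D,L,R$ be positive integers. The graph $\Lambda$ has the vertices
$(t,x,Z)\in\{0,\dots,L\}\times\bZ^D\times\bZ$, where $t$ is the layer. For
$t<L$ and $m\in\{0,\dots,R-1\}^D$ there is an edge of {\em slope} $m$ from
$(t,x,Z)$ to $(t+1,\ x+m,\ Z+|m|^2)$. For $\mu\in\{0,\dots,R-1\}^D$ and a
vertex $v=(t,x,Z)$ put
$$
 X_\mu(v)=x-t\mu,\qquad \Phi_\mu(v)=Z-2\langle\mu,x\rangle+t|\mu|^2 .
$$

\begin{lemma}\label{le:walk}
If a walk in $\Lambda$ from $v$ in layer $0$ to $v'$ in layer $L$ has $j$
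backward steps, then
\begin{equation}\label{eq:walk}
 |X_\mu(v')-X_\mu(v)|^2\le
 (L+2j)\bigl(\Phi_\mu(v')-\Phi_\mu(v)+2jDR^2\bigr).
\end{equation}
If $j=0$ and $\Phi_\mu(v')=\Phi_\mu(v)$, then every step has slope $\mu$.
\end{lemma}

\proof A forward step of slope $m$ adds $m-\mu$ to $X_\mu$ and $|m-\mu|^2$
to $\Phi_\mu$. A backward step subtracts the same quantities. Since
$|m-\mu|^2\le DR^2$, the sum of $|m-\mu|^2$ over all $L+2j$ steps is at most
$\Phi_\mu(v')-\Phi_\mu(v)+2jDR^2$. The Cauchy--Schwarz inequality gives
(\ref{eq:walk}), and the last assertion follows from the same bound. \qed

\subsection{Long lines coded by words}\label{ss:words}

Fix an even integer $D\ge2$ and an integer $k\ge1$. Implied constants may
depend on $D$ and $k$. For $q\ge2$ put
$$
 L=q^2,\qquad R=q^k .
$$
Let $M$ be given by Lemma~\ref{le:behrend}, and let $B$ be the set of
multiples of $3D$ in $\{0,\dots,q-1\}$. A {\em word} $w$ is a list of
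vectors
$$
 b_0\in B^{D+2k},\quad b_1,\dots,b_{k+2}\in B^D,\quad
 a_1,\dots,a_k\in M^D,\quad h_1,\dots,h_{k+1}\in M^2 .
$$
Their coordinates are the {\em digits} of $w$. We write $b_i(w)$, $a_i(w)$
and so on when the word has to be named. A word has
$$
 p=2kD+3D+4k+2
$$
digits, and the set $W$ of all words satisfies
\begin{equation}\label{eq:W}
 |W|\ge q^pe^{-O(\sqrt{\log q})}.
\end{equation}

Put $\bar h_i=qh_i[1]+h_i[2]$, and define
$$
 m_s=\sum_{i=1}^{\min(s,k)}q^{k-i}a_i,\quad m=m_k,\quad
 y=\sum_{i=1}^{k+2}q^{k+2-i}b_i,\quad
 h=\sum_{i=1}^{k+1}q^{2(k+1-i)}\bar h_i .
$$
Thus the $a_i$, the $b_i$ with $i\ge1$, and the $h_i$ hold the base $q$
digits of the slope $m$, the position $y$, and the height $h$. For
$0\le t\le L$ define $x_t,z_t\in\bZ^D$ by
$$
 x_t=y+tm,\qquad
 z_t[c]=2\sum_{i=1}^{k+2}q^{k+2-i}\,m_i[c]\,b_i[c]+t\,m[c]^2 .
$$
Note that $x_t[c]$ and $z_t[c]$ depend only on $t$ and on the digits
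$a_i[c]$, $b_i[c]$ with $i\ge1$.

Take a separate copy of $\Lambda$ for every value of $b_0$. The {\em line}
$A(w)$ is the path in copy $b_0(w)$ with vertices
$$
 v_t(w)=\Bigl(t,\ x_t,\ h+\sum_{c=1}^D z_t[c]\Bigr),\qquad t=0,\dots,L .
$$
All its edges have slope $m$. The union of the lines is called the
{\em core}.

\begin{lemma}\label{le:core}
The lines are pairwise edge-disjoint. Each layer of the core has
$O(q^{\nu-2})$ vertices, where $\nu=kD+3D+4k+4$. Hence the core has
$O(q^\nu)$ vertices.
\end{lemma}

\proof An edge of $A(w)$ determines $b_0$ and $m$, and then $y$. This gives
all $a_i$ and $b_i$, hence $z_t$, hence $h$. So it determines $w$. There are
at most $q^{D+2k}$ copies of $\Lambda$. We also have $0\le x_t[c]<2q^{k+2}$,
and the last coordinate of $v_t(w)$ is nonnegative and $O(q^{2k+2})$.
Finally, $(D+2k)+D(k+2)+(2k+2)=\nu-2$. \qed

The definition of $z_t$ is chosen to make the following estimates true.

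\begin{lemma}\label{le:scale}
Let $1\le s\le k$, $\rho=q^{k-s}$ and $\mu=m_s(w)$. For all $t$ and $c$,
\begin{eqnarray}
 0\ \le& x_t[c]-t\mu[c]-\displaystyle\sum_{i=1}^{s}q^{k+2-i}b_i[c]
   &<\ 2L\rho, \label{eq:x}\\
 0\ \le& z_t[c]-2\mu[c]x_t[c]+t\mu[c]^2-E[c]&<\ 3L\rho^2. \label{eq:z}
\end{eqnarray}
Here $E$ depends only on $a_1,\dots,a_s$ and $b_1,\dots,b_{s-1}$, and $E=0$
if $s=1$. If $s=k$, then the middle expression of {\rm(\ref{eq:z})} is zero.
\end{lemma}

\proof We have $0\le m_i[c]-\mu[c]<\rho$ for $i\ge s$, and
$\sum_{i>s}q^{k+2-i}b_i[c]<q^{k+2-s}=L\rho$. This gives (\ref{eq:x}). Next,
$$
 z_t[c]-2\mu[c]x_t[c]+t\mu[c]^2
 =2\sum_{i=1}^{k+2}q^{k+2-i}\bigl(m_i[c]-\mu[c]\bigr)b_i[c]
  +t\bigl(m[c]-\mu[c]\bigr)^2 .
$$
Let $E[c]$ be the contribution of the terms with $i<s$. The term $i=s$
vanishes. The terms with $i>s$ contribute less than $2L\rho^2$, and the
last square contributes less than $L\rho^2$. These contributions are
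nonnegative, and they vanish if $s=k$. \qed

\subsection{The two names of a line}\label{ss:names}

We match each digit from $M$ with a digit from $B$. The following vectors
are matched coordinate by coordinate:
\begin{itemize}
\item $b_0$ with $(a_1,h_1,\dots,h_k)$;
\item $b_i$ with $a_{i+1}$, for $1\le i<k$;
\item $(b_k[1],b_k[2])$ with $h_{k+1}$.
\end{itemize}
The remaining digits are called {\em free}. They are $b_k[c]$ for $c\ge3$,
and $b_{k+1}[c]$, $b_{k+2}[c]$ for all $c$. Half of them have odd $c$.

\begin{definition}
The {\em left name} $S(w)$ lists the differences $\tau-\alpha$ over all
matched pairs $(\tau,\alpha)\in B\times M$, and the free digits with odd
$c$. The {\em right name} $T(w)$ lists the sums $\tau+\alpha$, and the free
digits with even $c$.
\end{definition}

Each name has $p/2$ entries, so there are at most $(2q)^{p/2}$ names of each
kind. The two names together determine the word. Lemma~\ref{le:triangle}
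gives the following rule.

\medskip\noindent
(R)\quad {\em Suppose that $S(w')=S(w)$ and $T(w'')=T(w)$. If $w'$ and $w''$
agree in the $B$-digit of a matched pair, then $w$, $w'$ and $w''$ agree in
both digits of that pair.}

\begin{lemma}\label{le:unique}
Suppose that $S(w')=S(w)$ and $T(w'')=T(w)$. If $Q$ is a path of length $L$
in the core from $v_0(w')$ to $v_L(w'')$, then $w'=w''=w$ and $Q=A(w)$.
\end{lemma}

\proof The path has no backward step, and it stays in one copy of
$\Lambda$. So $w'$ and $w''$ agree in $b_0$. By (R) they also agree in
$a_1,h_1,\dots,h_k$. In particular, $|h(w')-h(w'')|<q^2=L$.

We show by induction that they agree in $b_s$ for $s=1,\dots,k$. Suppose
that they agree in $b_i$ for all $i<s$. By (R) they agree in
$a_1,\dots,a_s$. Thus $\mu=m_s$ and the vector $E$ of Lemma~\ref{le:scale}
are the same for both words. Summing (\ref{eq:z}) over $c$, we get
$$
 \Phi_\mu(v_L(w''))-\Phi_\mu(v_0(w'))<L+3DL\rho^2\le(3D+1)L\rho^2 .
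$$
Now (\ref{eq:walk}) with $j=0$ yields
$$
 |X_\mu(v_L(w''))-X_\mu(v_0(w'))|<\sqrt{3D+1}\,L\rho\le(3D-2)L\rho .
$$
If the two values of $b_s[c]$ were different, they would differ by at least
$3D$. By (\ref{eq:x}) the left-hand side would then exceed $(3D-2)L\rho$.
This completes the induction.

By (R) the two words now agree in all $a_i$ and all $h_i$. Take $s=k$, so
that $\mu$ is their common slope. The last assertion of
Lemma~\ref{le:scale} gives $\Phi_\mu(v_L(w''))=\Phi_\mu(v_0(w'))$. By
Lemma~\ref{le:walk} every step of $Q$ has slope $\mu$. Hence $Q=A(w')$ and
$y(w')=y(w'')$, so $w'=w''$. This word has both names of $w$, and therefore
it equals $w$. \qed

\section{Constructions}

\subsection{Distance preservers, the proof of Theorem~\ref{th:subset}}
\label{ss:subset}

We may assume $\eps<1$. Take $D=k$ even. Then $p/2=k^2+\frac72k+1$ and
$\nu=k^2+7k+4$, so we can fix $k$ with $p/(2\nu)>1-\eps$. Let $q$ be the
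largest integer with $2(2q)^{p/2}\le\sigma$.

Add to the core a layer $-1$ consisting of the left names and a layer $L+1$
consisting of the right names. For every word $w$, join $S(w)$ to $v_0(w)$
and $T(w)$ to $v_L(w)$. Let $\Sigma$ consist of all names and enough new
isolated vertices to make $|\Sigma|=\sigma$. The graph has
$O(\sigma^{2\nu/p})$ vertices. For large $\sigma$ this is at most
$\sigma^{1/(1-\eps)}\le n$, and we add isolated vertices to reach $n$.

The distance of $S(w)$ and $T(w)$ is $L+2$. A path of this length between
them has only forward steps. It enters the core at some $v_0(w')$ with
$S(w')=S(w)$, and leaves it at some $v_L(w'')$ with $T(w'')=T(w)$. By
Lemma~\ref{le:unique} it contains $A(w)$. So every distance preserver for
$\Sigma$ contains all lines. By Lemma~\ref{le:core} and (\ref{eq:W}) it has
at least $L|W|\ge q^{p+2-o(1)}=\sigma^{2+4/p-o(1)}$ edges. We may take
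$\delta=2/p$. \qed

\subsection{Funnels}\label{ss:funnel}

From now on $D=6$ and $k=3$, so that
$$
 L=q^2,\qquad R=q^3,\qquad p=68,\qquad \nu=52 .
$$
There are $O(q^{34})$ names, and each layer of the core has $O(q^{50})$
vertices.

A spanner may use paths with backward steps. If the names were joined
directly to the core, then one backward step could lead to a distant line.
We therefore attach them through two {\em funnels}, one at layer $t=0$ and
one at layer $t=L$. The two sides are treated together, with this notation:
$$
\begin{array}{llll}
 \mbox{for } t=0: & N=S, & J=\{4,6\}, & \eta=-1;\\
 \mbox{for } t=L: & N=T, & J=\{3,5\}, & \eta=+1.
\end{array}
$$
On either side, the digits $b_3[c],b_4[c],b_5[c]$ with $c\in J$ are free and
do not occur in $N$.

Fix a side. For a word $w$ put $\zeta(w)=h+\sum_{c\notin J}z_t[c]$, and
define
\begin{eqnarray*}
 P(w)&=&(N(w),\ b_0,\ b_1),\\
 \kappa(w)&=&(b_0,\ b_1,\ a_1,\ h_1),\\
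 U(w)&=&\bigl(b_0,\ \zeta,\ (x_t[c])_{c\notin J},\
   (a_1[c],\,a_2[c],\,b_1[c],\,b_2[c]+\eta a_3[c])_{c\in J}\bigr),\\
 \lambda(w)&=&\bigl(b_0,\ \lfloor\zeta/q^6\rfloor,\ (x_t[c])_{c\notin J},\
   (a_1[c],\,b_1[c])_{c\in J}\bigr).
\end{eqnarray*}
We call $P(w)$ a {\em port}. Observe that $P(w)$ determines $\kappa(w)$,
because $b_0$ is matched with $(a_1,h_1,h_2,h_3)$. Also, $U(w)$ determines
$\lambda(w)$.

Let $P^*(w)$ be a second copy of $P(w)$. The funnel is the union, over all
words $w$, of the paths
\begin{equation}\label{eq:funnel}
 P(w)\ \Longleftrightarrow\ P^*(w)\ \longleftrightarrow\
 (U(w),\kappa(w))\ \Longleftrightarrow\ U(w)\ \longleftrightarrow\
 (v_t(w),\lambda(w))\ \Longleftrightarrow\ v_t(w).
\end{equation}
Two paths share a vertex in one of these six positions exactly when their
labels there are equal. A single arrow is an edge. A double arrow is a
{\em connector}, a path of three edges whose two inner vertices have
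degree~$2$. Only one connector is used for a given pair of endpoints. So
each path in (\ref{eq:funnel}) has length $11$, and the funnel has three
{\em tiers} of connectors. The two funnels are disjoint, and they meet the
core only in the vertices $v_t(w)$.

We shall use Lemma~\ref{le:scale} with $s=1$. If $\mu[c]=q^2a_1[c]$, it
gives
\begin{eqnarray}
 x_t[c]-t\mu[c]&\in& q^4b_1[c]+[0,2q^4),\label{eq:x1}\\
 \phi_c:=z_t[c]-2\mu[c]x_t[c]+t\mu[c]^2&\in&[0,3q^6).\label{eq:z1}
\end{eqnarray}

\begin{lemma}\label{le:count}
Each funnel has $O(q^{52})$ vertices. Each port equals $P(w)$ for at most
$q^{16}$ words $w$.
\end{lemma}

\proof There are $O(q^{34+12+6})=O(q^{52})$ ports. A port determines $b_0$,
$b_1$ and the digits matched with them. The word is then determined by
$a_3$, $h_4$ and the eight free digits not occurring in $N$. These are $16$
digits.

The four parts of $U$ take $O(q^{12})$, $O(q^8)$, $O(q^{20})$ and $O(q^8)$
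values, so $U$ takes $O(q^{48})$ values. By (\ref{eq:x1}) and
(\ref{eq:z1}), the numbers $x_t[c]$ and $a_1[c]$ leave $O(1)$ choices for
$b_1[c]$, and they determine $z_t[c]$ up to an error of $3q^6$.

Suppose that $U$ and the four digits $a_1[c]$, $c\notin J$, are given. Then
$h=\zeta-\sum_{c\notin J}z_t[c]$ is known up to $O(q^6)$. This leaves $O(1)$
choices for $\bar h_1=\lfloor h/q^6\rfloor$, and so for $\kappa$. Hence
$(U,\kappa)$ takes $O(q^{48+4})$ values.

Suppose that $v_t(w)$ and the two digits $a_1[c]$, $c\in J$, are given. Then
$\zeta$ is known up to $O(q^6)$, which leaves $O(1)$ choices for $\lambda$.
Hence $(v_t,\lambda)$ takes $O(q^{50+2})$ values.

Finally, each connector is determined by its first endpoint in
(\ref{eq:funnel}). \qed

\begin{lemma}\label{le:funnel}
Let $Q$ be a path in a funnel from a port $P(w_0)$ to a core vertex $v$,
using exactly one connector of each tier. Put $\mu=q^2a_1(w_0)$.
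\begin{itemize}
\item[\rm(i)] The vertex $v$ lies in copy $b_0(w_0)$ of $\Lambda$, and
$$
 X_\mu(v)\in q^4b_1(w_0)+[0,2q^4)^6,\qquad
 -7q^6<\Phi_\mu(v)-q^6\bar h_1(w_0)<26q^6 .
$$
\item[\rm(ii)] If $Q$ has length $11$, then $v=v_t(w')$ for some word $w'$
with $N(w')=N(w_0)$.
\end{itemize}
\end{lemma}

\proof (i) Since $P$ determines $\kappa$, the value of $\kappa$ stays
constant along $Q$ between the first and second tiers. So $Q$ leaves the
second tier at a vertex $U(w_1)$ with $\kappa(w_1)=\kappa(w_0)$. Since $U$
determines $\lambda$, the value of $\lambda$ stays constant between the
second and third tiers. So $v=v_t(w_2)$ for a word with
$\lambda(w_2)=\lambda(w_1)$. In particular, $b_0(w_2)=b_0(w_0)$.

The relations (\ref{eq:x1}) and (\ref{eq:z1}) hold with our $\mu$ for $w_1$
and all $c$. They also hold for $w_2$ and $c\in J$, where $a_1[c]$ and
$b_1[c]$ are the same as for $w_1$. For $c\notin J$ the words $w_1$ and
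$w_2$ have the same $x_t[c]$. This proves the assertion on $X_\mu(v)$. Next,
$$
 \Phi_\mu(v_t(w_1))=h(w_1)+\sum_{c=1}^6\phi_c(w_1)
 \in q^6\bar h_1(w_0)+[0,19q^6),
$$
while
$$
 \Phi_\mu(v_t(w_2))-\Phi_\mu(v_t(w_1))
 =\zeta(w_2)-\zeta(w_1)+\sum_{c\in J}\bigl(\phi_c(w_2)-\phi_c(w_1)\bigr).
$$
The last expression is less than $q^6+2\cdot3q^6$ in absolute value.

(ii) Now $Q$ has a single edge between consecutive tiers. So there are words
$w_1,w_2$ with $P(w_1)=P(w_0)$, $U(w_2)=U(w_1)$ and $v=v_t(w_2)$. Obtain
$w'$ from $w_1$ by replacing the digits $a_i[c]$ and $b_i[c]$, for all
$i\ge1$ and $c\in J$, with those of $w_2$.

Since $U(w_1)=U(w_2)$, this does not change $a_1[c]$, $a_2[c]$, $b_1[c]$ or
$b_2[c]+\eta a_3[c]$. The digits $b_3[c],b_4[c],b_5[c]$ do not occur in $N$.
Hence $N(w')=N(w_1)=N(w_0)$.

The word $w'$ has the same $b_0$, $\zeta$ and $x_t[c]$, $c\notin J$, as
$w_1$, and therefore as $w_2$. For $c\in J$ it has the same $x_t[c]$ and
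$z_t[c]$ as $w_2$. Hence $v_t(w')=v_t(w_2)=v$. \qed

\subsection{Graphs without sparse spanners, the proof of
Theorem~\ref{th:main}}\label{ss:main}

Start with the core and the two funnels. We write $P_0(w)$ and $P_L(w)$ for
the ports of $w$ on the two sides. For every name $N$, left or right, add a
new set $V_N$ of $q^{18}$ vertices. Join each vertex of $V_N$ to all ports
of that side whose first entry is $N$. Call the resulting graph $G$.

The graph $G$ is layered, and hence bipartite. The sets $V_N$ form the
layers $-12$ and $L+12$. Since $34+18=52$, Lemmas~\ref{le:core}
and~\ref{le:count} show that $G$ has $O(q^{52})$ vertices.

Let $H$ be a $5$-additive spanner of $G$. Call a port {\em full} if $H$
contains all $q^{18}$ edges that join it to its set $V_N$.

\begin{proposition}\label{pr:three}
For every word $w$, the port $P_0(w)$ is full, or the port $P_L(w)$ is full,
or $H$ contains the whole line $A(w)$.
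\end{proposition}

\proof Suppose that neither port is full. Choose $u\in V_{S(w)}$ and
$u'\in V_{T(w)}$ such that the edges $uP_0(w)$ and $u'P_L(w)$ are missing
from $H$. We have $d_G(u,u')=L+24$. So $H$ contains a path $Q$ from $u$ to
$u'$ of length at most $L+29$. It has at most two backward steps.

A path from $u$ to $u'$ that enters a connector must traverse it completely.
Doing so backwards takes three backward steps. Each of the six tiers
separates $u$ from $u'$, so $Q$ uses exactly one connector of each tier.
Thus $Q$ splits into five consecutive parts:
\begin{itemize}
\item $Q_1$, from $u$ to a port $P_0(w')$ with $S(w')=S(w)$;
\item $Q_2$, through the left funnel to a core vertex $v$ in layer $0$;
\item $Q_3$, inside the core, to a vertex $v'$ in layer $L$;
\item $Q_4$, through the right funnel to a port $P_L(w'')$ with
$T(w'')=T(w)$;
\item $Q_5$, from this port to $u'$.
\end{itemize}

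We first show that the two ports are those of $w$. Apply
Lemma~\ref{le:funnel}(i) to $Q_2$ and to the reverse of $Q_4$. The part
$Q_3$ stays in one copy of $\Lambda$, so $b_0(w')=b_0(w'')$. By (R), the
words $w,w',w''$ agree in $b_0$, $a_1$ and $h_1$. So the same
$\mu=q^2a_1(w)$ serves on both sides, and
$\Phi_\mu(v')-\Phi_\mu(v)<33q^6$. Inequality (\ref{eq:walk}) for $Q_3$, with
$j\le2$, gives
$$
 |X_\mu(v')-X_\mu(v)|^2\le(q^2+4)(33q^6+24q^6)\le114q^8<(11q^4)^2 .
$$
If $b_1(w')\ne b_1(w'')$, then these vectors differ by at least $3D=18$ in
some coordinate. Lemma~\ref{le:funnel}(i) would then give
$|X_\mu(v')-X_\mu(v)|>16q^4$. Hence $b_1(w')=b_1(w'')$, and by (R) both
equal $b_1(w)$. Therefore $P_0(w')=P_0(w)$ and $P_L(w'')=P_L(w)$.

By the choice of $u$ and $u'$, neither $Q_1$ nor $Q_5$ is a single edge. So
each of them has a backward step, and $Q_2$, $Q_3$, $Q_4$ have none. By
Lemma~\ref{le:funnel}(ii), the vertex $v$ starts a line with left name
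$S(w)$, and $v'$ ends a line with right name $T(w)$. Now
Lemma~\ref{le:unique} shows that $Q_3=A(w)$. So $H$ contains $A(w)$. \qed

One of the three alternatives holds for at least $|W|/3$ words. If it is the
first or the second, then by Lemma~\ref{le:count} at least $|W|/(3q^{16})$
ports are full. Each of them accounts for $q^{18}$ edges of $H$, and these
edge sets are disjoint. If it is the third, then $H$ contains at least
$|W|/3$ edge-disjoint lines of $q^2$ edges each. In every case (\ref{eq:W})
gives
$$
 |E(H)|\ge\frac13\,q^2|W|\ge q^{70}e^{-O(\sqrt{\log q})}.
$$

Given a large $n$, take $q=\lfloor c_0n^{1/52}\rfloor$, where the constant
$c_0>0$ is small enough that $G$ has at most $n$ vertices. Add isolated
vertices to reach $n$. Since $70/52=35/26$, Theorem~\ref{th:main} follows.
\qed

\section{Conclusion}

Additive spanners with constant error come in three different sizes. The
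exponent is $3/2$ for $\beta=2,3$, and it is $4/3$ for $\beta\ge6$. For
$\beta=4,5$ the size lies strictly between these two powers of $n$:
$$
 n^{35/26-o(1)}\le s_5(n)\le s_4(n)\le n^{7/5+o(1)}.
$$
We do not claim that $35/26$ is best possible.

\begin{problem}
Determine $\lim_{n\to\infty}\log s_4(n)/\log n$, if it exists.
\end{problem}

\end{document}
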